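\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\dist}{\mathrm{dist}}
\numberwithin{equation}{section}
\begin{document}

\title{\large\textbf{ALMOST SURE LINEAR GROWTH IN MULTI-PARTICLE DIFFUSION LIMITED AGGREGATION ON $\Z^d$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent An aggregate on $\Z^d$, $d\geq 2$, grows by absorbing particles from an exclusion process with density $\rho$. We prove that, for $\rho$ close to 1, it almost surely encloses a linearly growing ball at all large times. This was conjectured by Sidoravicius and Stauffer, who obtained it with positive probability. The proof treats the aggregate and the holes in front of it as competing types, and uses the spiral construction of Deijfen, H\"aggstr\"om and Bagley. We also show that the aggregate almost surely has positive speed whenever $\rho\geq 30/\sqrt d$.
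\end{abstract}

\section{Introduction}

Sidoravicius and Stauffer (2019) study multi-particle diffusion limited aggregation (MDLA) and show that, at high density, the aggregate has a positive probability of spreading linearly. We take their result further in two ways. Theorem \ref{th:main} raises the probability to one, as they conjectured. Theorem \ref{th:low} gives positive speed at arbitrarily low density, provided that the dimension is large.

At time 0 the aggregate consists of the origin, and every other site of $\Z^d$ independently holds a particle with probability $\rho$. A particle attempts to jump to each neighboring site at rate 1, and jumps onto other particles are suppressed. A particle that attempts to jump onto the aggregate stays where it is and becomes part of the aggregate. Let $A_t$ be the aggregate at time $t$, and let $\bar A_t$ be the set of sites from which every path to infinity meets $A_t$.

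For $d=1$ and $\rho<1$ the growth is only diffusive, since the vacant sites pile up in front of the aggregate; see Chayes and Swindle (1996) and Kesten and Sidoravicius (2008). For $d\geq2$ the aggregate can go around vacant sites and trap them. Sidoravicius and Stauffer (2019, Theorem 1.1) prove that, for $\rho$ close to 1, the set $\bar A_t$ contains a ball of radius $ct$ for all $t$ with positive probability. Their argument needs a good start. After a bad start, two outcomes are conceivable:
\begin{itemize}
\item[1.] The aggregate stays wrapped in an ever thicker layer of vacant sites, as in one dimension.
\item[2.] The aggregate breaks through the layer and encloses it.
\end{itemize}
Following their Remark 1.2, they conjecture that the probability of linear growth for all $t\geq t_0$ tends to 1 with $t_0$, and they single out the low density stage as the part that is not understood. Our main result confirms the conjecture. Let $\|\cdot\|$ be the norm whose unit ball is the asymptotic shape of the rate 1 Richardson model, and write $B(x,r)=\{y\in\Z^d;\ \|y-x\|\leq r\}$.

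\begin{theorem}\label{th:main}
For $d\geq2$ and $\varepsilon>0$ there is a $\rho_0<1$ such that, if $\rho>\rho_0$, then almost surely
$$B(0,(1-\varepsilon)t)\subset\bar A_t\subset B(0,(1+\varepsilon)t)$$
for all large $t$.
\end{theorem}

Sidoravicius and Stauffer also ask whether the speed is positive for every $\rho>0$. For the variant where the particles move independently, Sly (2021) proves linear growth at densities above 1 when $d=1$, and above $5/6$ when $d\geq 2$. For the exclusion model we know of no earlier result away from $\rho=1$.

\begin{theorem}\label{th:low}
If $\rho\geq30/\sqrt d$, then there is an $s>0$ such that almost surely $\max\{y_1;\ y\in A_t\}\geq st$ for all large $t$.
\end{theorem}

\textbf{Remark 1.1} Thus every positive density gives positive speed in all large dimensions. We do not settle the case of small $\rho$ in a fixed dimension, and Theorem \ref{th:main} does not assert that a limiting shape exists.

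The proof of Theorem \ref{th:main} follows the plan of the key proposition in Deijfen, H\"aggstr\"om and Bagley (2004), which goes back to H\"aggstr\"om and Pemantle (2000). A faster type that has a lead can travel along spiral channels and surround a slower one, and if it keeps getting such chances, L\'evy's 0-1 law makes it succeed. Here the faster type is the aggregate and the slower one consists of the vacant sites that it has touched. This point of view, and the use of encirclement on all scales, are due to Sidoravicius and Stauffer (2019); see also Dauvergne and Sly (2023). We need a version that works next to an arbitrarily large bad region, and we prove one from scratch.

The main new step is to show that the aggregate always regains the lead. It builds on two observations in Sly (2021): a front moving at a small speed $v$ receives a flux of about $\rho v$ per site, and for $d\geq2$ the neighbors of a tip help it to advance. Sly relies on the Poisson structure of independent particles, which the exclusion process lacks. We use instead a descent through scales, in which a depleted layer of thickness $k$ is reduced to one of thickness $\sqrt k$.

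Section 2 constructs the model and Section 3 collects auxiliary results. The descent is carried out in Section 4 and the encirclement in Section 5. The two theorems are proved in Sections 6 and 7. Throughout, $d\geq2$, the maximum norm is denoted by $|\cdot|$, and $y_1$ is called the height of $y$. The constants $c$ and $C$ may change from line to line.

\section{Construction of the model}

Give each edge an independent rate 1 Poisson clock and put one \emph{label} on each site. When a clock rings, the labels at the two ends of the edge trade places. A label then performs a simple random walk with rate 1 to each neighbor, and so does its time reversal. Independently, mark each label as a \emph{particle} with probability $\rho$ and as a \emph{vacancy} otherwise.

A \emph{state} is a pair $(A,H)$ of disjoint finite sets, where $A$ is non-empty and connected. Given an initial state $(A_0,H_0)$, the labels in $A_0\cup H_0$ are called \emph{used} and the others \emph{fresh}. When a fresh label jumps from a site $x$ into the aggregate it becomes used, and if it is a particle, then $x$ is added to the aggregate. Let $U_t$ be the set of positions of the used labels. Then $A_t\subset U_t$, and the elements of $H_t=U_t\setminus A_t$ are called \emph{holes}. The fresh particles move exactly as the non-aggregated particles in MDLA, so MDLA is obtained from the state $(\{0\},\emptyset)$.

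Let $\mathcal F_t$ be generated by the clocks up to time $t$ and the marks of the labels used by then. The marks of the fresh labels are still i.i.d.\ given $\mathcal F_t$, so $(A_t,H_t)$ is a Markov chain. In this chain a hole jumps at rate 1 to each neighboring site outside $U_t$. A hole is \emph{created} at $x$ when a fresh vacancy jumps from $x$ into the aggregate.

Every site of $U_t$ is the endpoint of a self-avoiding path from $U_0$ whose edges ring at increasing times in $[0,t]$. For any site $y$,
\begin{equation}\label{eq:chain}
P(\textrm{some path of $j$ edges ending at $y$ rings in order during }[0,t])\leq (2dt)^j/j!,
\end{equation}
where again the paths are self-avoiding. In particular the chain does not explode.

Put $D_t=\bigcup_{s\leq t}H_s$, with $D_t=\emptyset$ for $t<0$. Each connected component of $D_t$ meets $H_0$ or is adjacent to $A_t$. A site that joins the aggregate before it is visited by a hole is never visited by one.

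For an edge $e$, let $\tau_e$ be the time from the moment when $e$ first has an endpoint in the aggregate until its next ring. Call $x$ a \emph{seed} if the first fresh label that jumps from $x$ into the aggregate is a vacancy. When these moments never come, use independent copies. By the strong Markov property, the $\tau_e$ are i.i.d.\ unit exponentials, and the sites are seeds independently with probability $1-\rho$. Holes are created only at seeds.

\section{Preliminaries}

Let $T(x,y)$ be the first passage time for the weights $\tau_e$. We use two standard facts. The shape theorem states that $T(0,y)/\|y\|\to1$ almost surely as $|y|\to\infty$ (Richardson 1973, Cox and Durrett 1981). Also, for each $\delta>0$,
\begin{equation}\label{eq:conc}
P\big(|T(0,y)-\|y\||>\delta m\big)\leq Ce^{-c\sqrt m}\qquad\textrm{for }\|y\|\leq3m;
\end{equation}
see Kesten (1993) and Auffinger, Damron and Hanson (2017, Chapter 3). Put $\beta=\|(1,\ldots,1)\|$. By symmetry and convexity,
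$$\|e_1\|\,|y|\leq\|y\|\leq\beta|y|.$$
However the aggregate pushes it, a hole has drift at most 1 in each coordinate. The first lemma therefore says that holes are the slower type.

\begin{lemma}\label{le:beta}
We have $\beta<1$.
\end{lemma}

\emph{Proof:} From the origin, follow the fastest path that consists of two steps in positive coordinate directions, and repeat from its endpoint. The stages are i.i.d., with mean displacement $(2/d)(1,\ldots,1)$. Taking the fastest single step twice would need mean time $2/d$, and this is not optimal with positive probability. So a stage has mean duration less than $2/d$. The law of large numbers and the shape theorem give $\beta<1$.\hfill$\Box$

Next comes the spiral. Since $d\geq2$, there is an $L<\infty$ such that any two points of the unit sphere of $\|\cdot\|$ are joined on the sphere by a curve of length at most $L$. Lengths of curves and $\dist$ always refer to $\|\cdot\|$.

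\begin{lemma}\label{le:spiral}
Let $\delta>0$ and $\Lambda_0=e^{L/\delta}$. If $\|w\|\geq\Lambda_0\|u\|>0$, there is a $(1+\delta)$-Lipschitz curve $\gamma:[\|u\|,\|w\|]\to\R^d$ from $u$ to $w$ with $\|\gamma(r)\|=r$.
\end{lemma}

\emph{Proof:} Take $\gamma(r)=r\,\omega(\log(r/\|u\|))$, where $\omega$ moves on the unit sphere from $u/\|u\|$ to $w/\|w\|$ at speed at most $\delta$.\hfill$\Box$

The following is a form of the comparison inequality in Liggett (1985, Chapter VIII). Fix a time $t$, a set of labels, and a deterministic set $W=\{(y,s);\ s\geq w(y)\}$. Stop each label when its trajectory meets $W$, and give label $i$ a reward $\phi_i\in[0,\bar q]$. The reward is a given function of the position at time $t$ if the label is not stopped by then, and a given function of the last jump if it is stopped by jumping into $W$. Otherwise it is 0. All rewards may also be multiplied by the indicator that the label is a particle.

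\begin{lemma}\label{le:neg}
If $\Sigma=\sum_i\phi_i$ has finite mean and $0<\eta<1$, then
$$P(\Sigma=0)\leq e^{-\E\Sigma/\bar q}\quad\textrm{and}\quad P(\Sigma\leq(1-\eta)\E\Sigma)\leq e^{-\eta^2\E\Sigma/(2\bar q)}.$$
\end{lemma}

\emph{Proof:} Both bounds follow in the usual way from $\E e^{-u\Sigma}\leq\prod_i\E e^{-u\phi_i}$, $u>0$. It is enough to prove this for finitely many labels. Let $M^i_s$ be the conditional expectation of $e^{-u\phi_i}$ given the clocks up to time $s$. While label $i$ is unstopped, $M^i_s$ is a function of $s$ and the position, and the function is the same for all $i$. These non-negative martingales have finite variation. Two of them jump together only when two unstopped labels trade places, and then they exchange values, so the product of their jumps is non-positive. By the product rule, $\prod_iM^i_s$ is a supermartingale.\hfill$\Box$

For a walk started at a site $y$ of positive height, consider three \emph{moves}.
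\begin{itemize}
\item[1.] Its first entrance into $\{x;\ x_1\leq0\}$ is at the origin.
\item[2.] Its first entrance into $\{x;\ x_1\leq0\}\setminus\{e_2\}$ is a jump from $e_1$ to the origin.
\item[3.] Its first entrance into $\{x;\ x_1<0\}\cup\{0\}$ is at the origin.
\end{itemize}
Let $q^i_\ell(y)$ be the probability that move $i$ is completed by time $\ell$. A move \emph{at $z$} is the translate by $z$. Put
$$\kappa=(2d)^{-3},\qquad c_1=1,\quad c_2=1+\kappa,\quad c_3=d/2,\qquad \Gamma_\ell=\{y;\ y_1\geq\ell^{1/4},\ |y|\leq\ell^{3/4}\}.$$

\begin{lemma}\label{le:flux}
For $i=1,2,3$ we have $q^i_\ell(y)\leq Cy_1^{-1/2}$ and
$$\sum_{y\in\Gamma_\ell}y_1q^i_\ell(y)\geq(c_i-o(1))\ell\qquad\textrm{as }\ell\to\infty.$$
\end{lemma}

\emph{Proof:} After any of the moves, the next jump is to $-e_1$ with probability $1/(2d)$. So $q^i_\ell(y)$ is at most $2d$ times the probability that the second coordinate is 0 when the first one reaches $-1$. That time is independent of the second coordinate, and it is less than $y_1$ with probability at most $C/y_1$. The first claim follows from the local limit theorem.

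Let $S$ be a walk on $\Z$ from 0, with rate 1 in each direction. Summing $q^1_\ell$ over all sites of height $g$ gives $P(\max_{s\leq\ell}S_s\geq g)=P(S_\ell\geq g)+P(S_\ell\geq g+1)$. Hence
$$\sum_{y_1\geq1}y_1q^1_\ell(y)=\sum_{g\geq1}g^2P(S_\ell=g)=\ell.$$
The sites outside $\Gamma_\ell$ contribute $O(\sqrt\ell)$, which settles $i=1$.

For $i=2,3$, let $p(w)$ be the probability that the move is eventually completed by a walk that first reaches height 0 at $w$. Require this first visit to occur in a fixed finite set $F$ by time $\ell-\sqrt\ell$, and allow time $\sqrt\ell$ for the rest. The computation above then gives the lower bound $(\sum_{w\in F}p(w)-o(1))\ell$.

For $i=2$ we have $p(0)=1$, and $p(e_2)\geq\kappa$ because of the path $e_2,\,e_1+e_2,\,e_1,\,0$. For $i=3$, translation invariance shows that $\sum_wp(w)$ is at least the expected number of sites visited by a walk before its height changes. Each of the other $d-1$ coordinates jumps before then with probability $1/2$, and its first jump leads to a new site. So $\sum_wp(w)\geq(d+1)/2$.\hfill$\Box$

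\section{Catching up with the holes}

In this section we assume that
$$\textrm{(I)}\ \ \rho\geq1-\kappa/10\qquad\textrm{or}\qquad\textrm{(II)}\ \ \rho\geq30/\sqrt d.$$
Let $M=11+40/\kappa$. For real $k\geq1$, a state $(A,H)$ is called \emph{$k$-exposed at $x\in A$} if
$$y_1-x_1\leq k+k^{-1}(|y-x|-k^{4M})^+\qquad\textrm{for all }y\in A\cup H.$$
Every state is $k$-exposed for all large $k$. Given $k$, and with $x$ taken as the origin, define
$$Q=\{y;\ |y|\leq k^{4M}/2\},\qquad h(y)=y_1-k^{-2M}|y|,\qquad X_t=\max_{y\in A_t\cap Q}h(y).$$
Let $z_t$ be a maximizer, chosen by a fixed rule. The process $X_t$ is non-negative and non-decreasing.

\begin{prop}\label{pr:descent}
There is a $K=K(d)$ such that, if $k\geq K$ and the initial state is $k$-exposed at the origin, then the following holds with probability at least $1-1/k$. We have $X_{k^M}\geq k^{M-1}$, and for every $t\in[k^{M-1},k^M]$ we have $|z_t|\leq k^{4M}/4$ and the state at time $t$ is $\sqrt k$-exposed at $z_t$.
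\end{prop}

\emph{Proof:} We let the aggregate make a sequence of attempts to rise one level. A record of rising by $\alpha$ per attempt produces a flux that makes the next attempt succeed with probability larger than $\alpha$. The surplus allows the attempts to become shorter and shorter. All estimates are for large $k$.

\emph{Step 1: The attempts.} Let $\alpha=\kappa/10$ in case (I) and $\alpha=1/4$ otherwise. Define
$$\ell_n=\max\{k^{10}(n+1)^{-\kappa/4},\,k^{1/4}\},\qquad t_n=\sum_{j<n}\ell_j,\qquad v_n=\alpha n/t_n,$$
and put $v=\alpha k^{-1/4}/2$ and $\Delta=k^{1/20}$. We use only the indices $n\geq n_0=\lceil k\rceil$ with $t_n\leq k^M$. For $j\leq n$ we have $\ell_n\leq\ell_j\leq\ell_n((n+1)/(j+1))^{\kappa/4}$. Therefore
\begin{equation}\label{eq:grid}
(1-\kappa/4-o(1))\alpha\leq v_n\ell_n\leq\alpha,\qquad v_n(t_n-t_m)\leq\alpha(n-m)\quad\textrm{for }m\leq n.
\end{equation}

\emph{Step 2: Typical behavior of the clocks.} For $t\in\{t_n,t_n+\ell_n/2\}$ and $z\in Q$, call a label \emph{$(z,t)$-pristine} if
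\begin{itemize}
\item[--] when $n<k^2$: it starts above height $z_1+k$ and stays above height $z_1$ until time $t$;
\item[--] when $n\geq k^2$: its height at each time $s\leq t$ exceeds $z_1+2\Delta-v_n(t-s)$.
\end{itemize}
Let $\zeta$ be the first time at which one of the following conditions is violated.
\begin{itemize}
\item[(E1)] Each label that has visited $Q$ has moved at most $vu/4+k^{1/3}$, in the maximum norm, over every time interval of length $u$.
\item[(E2)] Each $y\in U_t$ is within $Ck^M+|y|^{1/4}$ of $U_0$ in the maximum norm, for a suitable $C=C(d)$.
\item[(E3)] For $t$ and $z$ as above, $i=1,2,3$ and $\ell\in\{\ell_n,\ell_n/2\}$,
$$\sum_yq^i_\ell(y-z)\geq(1-\kappa/3)\,c_i\,\alpha\,\ell/\ell_n,$$
where the sum runs over the $y\in z+\Gamma_\ell$ that hold a $(z,t)$-pristine label at time $t$.
\end{itemize}
We claim that $P(\zeta\leq2k^M)\leq e^{-k^c}$.

A given label violates the bound in (E1) with probability at most $Ck^M\exp(-cvk^{1/3})$, and $vk^{1/3}$ is of order $k^{1/12}$. There are polynomially many labels that start within $k^{4M}$ of the origin, and by (\ref{eq:chain}) the others reach $Q$ with negligible probability. Condition (E2) also follows from (\ref{eq:chain}).

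For (E3), let $\pi(g)$ be the probability that the label at a site $y\in z+\Gamma_\ell$ of height $z_1+g$ is pristine. Note that $v_ng\to0$ and $\Delta/g\to0$ uniformly. Follow the label backwards, with $S$ as in Lemma \ref{le:flux}. If $n<k^2$, then $k^{10}\leq t\leq Ck^{12}$ and $v_n\leq k^{-9}$. The reflection principle gives
$$\pi(g)=P(k-g<S_t\leq k+g)\geq c\min\{1,g/\sqrt t\}\geq v_ng.$$
If $n\geq k^2$, put $\theta=v_n(1-v_n)$. Then $\exp(-\theta(S_u+v_nu))$ is a supermartingale, so
$$\pi(g)\geq1-e^{-\theta(g-2\Delta)}=(1-o(1))v_ng.$$
By Lemma \ref{le:flux} and (\ref{eq:grid}), the sum in (E3) has mean at least $(1-\kappa/4-o(1))c_i\alpha\ell/\ell_n$, and its terms are at most $Ck^{-1/32}$. Lemma \ref{le:neg} and a union bound over polynomially many choices prove the claim.

Before time $\zeta\wedge2k^M$, no label in (E1) moves further than $k^M$. Also, (E2) and the initial exposure show that all sites of $A_t\cap Q$ have height at most $Ck^M$. Since $h(z_t)\geq0$, we get
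\begin{equation}\label{eq:tip}
|z_t|\leq Ck^{3M}.
\end{equation}

\emph{Step 3: One attempt.} Write $z=z_{t_n}$. Let $\sigma_n$ be the first time from $t_n$ on at which the aggregate has a site $w$ with $w_1>z_1$ and $|w-z|\leq5k^M$. If $t_n<\zeta$ and $\sigma_n\leq t_{n+1}$, then $X$ increases by at least $1-5k^{-M}$ during the attempt.

Define $G_n\in\mathcal F_{t_n}$ and $\xi_n$ recursively. The event $G_n$ is that $t_n<\zeta$ and
\begin{equation}\label{eq:count}
\sum_{j=m}^{m'-1}\xi_j\geq(1+\kappa/8)\alpha(m'-m)-\Delta\qquad\textrm{for all }n_0\leq m\leq m'\leq n.
\end{equation}
Set $\xi_n=0$ if $G_n$ occurs and $\sigma_n\wedge\zeta>t_{n+1}$, and $\xi_n=1$ otherwise. We will show that
\begin{equation}\label{eq:attempt}
P(\xi_n=1\,|\,\mathcal F_{t_n})\geq(1+\kappa/4)\alpha.
\end{equation}
We may assume $G_n$. Then each earlier $\xi_j=1$ is a true rise, so
$$X_{t_n}-X_{t_m}\geq(1+\kappa/10)\alpha(n-m)-\Delta\qquad\textrm{for }n_0\leq m\leq n.$$
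If $n\geq k^2$, this gives $X_{t_n}-X_{t_{n_0}}\geq\alpha n+k$. Together with (\ref{eq:grid}) we obtain, for $n\geq k^2$,
\begin{equation}\label{eq:past}
X_{t_n}\geq v_nt_n+k,\qquad X_s\leq X_{t_n}-v_n(t_n-s)+\Delta+1\quad\textrm{for }0\leq s\leq t_n.
\end{equation}

Let $t\in\{t_n,t_n+\ell_n/2\}$ with $t<\sigma_n\wedge\zeta$, and let $z'$ satisfy $z'_1=z_1$ and $|z'-z|\leq2k^M$. We check that the labels counted in (E3) for $(z',t)$ are fresh at time $t$. Such a label has stayed within $4k^M$ of $z$. It started above height $k$, by definition if $n<k^2$ and by (\ref{eq:past}) otherwise, so it did not start in $U_0$. At a time $s\leq t_n$, the aggregate within $4k^M$ of $z$ had height less than $z_1+X_s-X_{t_n}+1$. During $[t_n,t]$ it had height at most $z_1$. In both ranges of $n$, using (\ref{eq:past}) in the second, the label was strictly higher. Hence it never entered the aggregate.

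In case (I), consider the labels counted in (E3) for $(z,t_n)$. By Lemma \ref{le:neg}, the conditional probability that a particle among them completes move 2 at $z$ by time $t_{n+1}$ is at least
$$1-\exp\{-\rho(1+\kappa/2)\alpha\}\geq(1-\kappa/10)^2(1+\kappa/2)\alpha\geq(1+\kappa/4)\alpha.$$
This particle enters the aggregate at the last jump of the move or earlier. If it first does so from a site above height $z_1$, that site joins the aggregate. Otherwise it jumps from $z+e_2$ to $z+e_2+e_1$, which then already belongs to the aggregate. Either way $\sigma_n\wedge\zeta\leq t_{n+1}$.

In case (II), split the attempt into two halves. By (E3), the expected number of the counted labels that are particles and complete move 3 at $z$ in the first half is at least $\rho d/20$. By Lemma \ref{le:neg} there are at least $\rho d/40$ of them, except with probability $e^{-\rho d/160}$. Each adds a new site of height at least $z_1$ to the aggregate. So, unless $\sigma_n\wedge\zeta$ has occurred, at half time there are $\rho d/40$ aggregate sites of height $z_1$ within $2k^M$ of $z$.

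Now apply (E3) at half time to each of these sites. The expected number of the counted labels that are particles and complete move 1 at one of them in the second half is at least $\rho^2d/400$. One such particle forces $\sigma_n\wedge\zeta\leq t_{n+1}$. By Lemma \ref{le:neg}, the left side of (\ref{eq:attempt}) is at least $1-e^{-\rho d/160}-e^{-\rho^2d/400}\geq1/2$. This proves (\ref{eq:attempt}) in both cases.

\emph{Step 4: Exposure.} By (\ref{eq:attempt}) and Azuma's inequality, a given pair $m,m'$ violates (\ref{eq:count}) with probability at most $e^{-c\Delta}$. So, with probability at least $1-1/k$, we have $\zeta>2k^M$ and all $G_n$ occur. Assume this, and let $t\in[k^{M-1},k^M]$ with $t_n\leq t<t_{n+1}$. Then $n+1\geq k^{M-11}$, so $\ell_n=k^{1/4}$ and $v_n\geq v$. Now (\ref{eq:past}) gives
$$k\leq X_t-vt+1,\qquad X_s\leq X_t-v(t-s)+2\Delta\quad\textrm{for }0\leq s\leq t.$$
In particular $X_{k^M}\geq k^{M-1}$.

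Write $z=z_t$ and let $y\in U_t$. Suppose first that $|y|\leq k^{4M}/4$. The label at $y$ was at some time $s$ at a site $y'\in A_s$, or at time $s=0$ at a site $y'\in U_0$. By (E1), $|y-y'|\leq v(t-s)/4+k^{1/3}$, so $y'\in Q$. In both cases $h(y')\leq X_t-v(t-s)+2\Delta$, and therefore $h(y)\leq h(z)+3k^{1/3}$. Thus
$$y_1-z_1\leq3k^{1/3}+k^{-2M}|y-z|\leq\sqrt k+k^{-1/2}(|y-z|-k^{2M})^+.$$
If instead $|y|>k^{4M}/4$, then (E2) and the initial exposure give $y_1\leq2|y|/k$. We also have $z_1\geq0$, and $|y-z|-k^{2M}\geq|y|/2$ by (\ref{eq:tip}). So the same upper bound on $y_1-z_1$ holds, and the state is $\sqrt k$-exposed at $z$.\hfill$\Box$

\section{A key proposition}

We now show that a lead of fixed size gives the aggregate a fixed chance to surround all the holes, however many there are. Fix $\delta\in(0,1/20)$ with $(1+2\delta)\beta\leq1-7\delta$, which is possible by Lemma \ref{le:beta}. Put $J=\lceil20/\delta\rceil$.

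\begin{prop}\label{pr:key}
For every large integer $m_0$ there is a $\rho_0<1$ such that the following holds for $\rho>\rho_0$. Suppose that $A_0$ contains the origin and $j_0e_1$, where $j_0=\lceil Jm_0/\|e_1\|\rceil$, and that
$$y_1\leq m_0+\delta|y|/2\qquad\textrm{for all }y\in H_0.$$
Then, with probability at least $1/2$, we have $B(0,(1-4\delta)t)\subset\bar A_t$ for all large $t$.
\end{prop}

We first fix the constants. Let $a=1-3\delta$, $b=1-6\delta$ and $\Lambda=300\Lambda_0$, with $\Lambda_0$ from Lemma \ref{le:spiral}. For an integer $N\geq100\Lambda J$, define
$$m_{n+1}=2^nNm_n,\qquad r_0=1,\qquad r_{n+1}=5\Lambda m_n,\qquad\epsilon_n=2r_n/m_n.$$
Starting from $a_0=1-\delta$ and $b_0=1-7\delta$, set
$$a_{n+1}=a_n-2\epsilon_n-(L+4)\Lambda m_n/m_{n+1},\qquad b_{n+1}=b_n+9\Lambda m_n/m_{n+1}.$$
Fix $N$ so large that, for all large $m_0$ and all $n$, we have $a_n-2\epsilon_n\geq1-2\delta$ and $b_n\leq b$. A spiral from Lemma \ref{le:spiral}, run at radial speed $a$, then has speed at most $a_n-2\epsilon_n$.

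Let $R=\lceil(1+\delta)m_0\rceil$ and $C_y=\{x;\ |x-y|\leq R\}$. Then $C_y\subset B(y,b_0m_0)$. Let $\sigma_y$ be the first time that $C_y$ contains a hole. Call $y$ \emph{$0$-bad} if one of the following occurs.
\begin{itemize}
\item[(i)] Some site of $B(y,a_0m_0)$ is not joined to $y$ by a path in $B(y,3m_0)$ with total $\tau$-weight at most $m_0$.
\item[(ii)] $C_y$ contains a seed.
\item[(iii)] $C_y$ contains no seed, $0<\sigma_y<\infty$, and $y\in D_{\sigma_y+m_0}$.
\end{itemize}
Call $y$ \emph{$(n+1)$-bad} if $B(y,5m_{n+1})$ contains two $n$-bad sites at distance more than $20m_n$ from each other.

\begin{lemma}\label{le:bad}
Let $m_0$ be large, and then let $\rho$ be close to $1$. From any initial state, with probability at least $1/2$ there is no $n$ for which $B(0,m_{n+2})$ contains an $n$-bad site.
\end{lemma}

\emph{Proof:} Put $p=\exp(-m_0^{1/3})$, and consider $j$ sites at mutual distances more than $8m_0$. We claim that the probability that all of them satisfy a given one of (i)--(iii) is at most $p^j$. For (i) this follows from (\ref{eq:conc}) and independence. For (ii) it holds when $1-\rho$ is small.

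For (iii), we may assume that the cubes $C_y$ miss $H_0$. Define
$$Z^y_t=\#C_y+\sum_{x\in H_t\cap C_y}\big(e^{\delta(R-|x-y|)}-1\big).$$
A site has at most one neighbor that is closer to $y$ in the maximum norm. So the jumps of holes give $Z^y$ a drift of at most $(e^\delta-1)Z^y$. Let $M^y_t=1$ before time $\sigma_y$, and afterwards let
$$M^y_t=e^{-(e^\delta-1)(t-\sigma_y)}Z^y_t/\#C_y.$$
Stop $M^y$ when a hole reaches $y$ or at time $\sigma_y+m_0$, and send it to 0 if a hole is created in $C_y$ before it is stopped. A hole that enters from outside has weight 0, so $M^y$ is a supermartingale. On (iii) its final value is at least $e^{\delta R-(e^\delta-1)m_0}/\#C_y\geq1/p$. The processes $M^y$ of our $j$ sites have no common jumps, so their product is a supermartingale, and the claim follows.

Consequently all $j$ sites are $0$-bad with probability at most $3\cdot2^jp^{j/3}\leq(6p^{1/3})^j$.

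By induction, an $n$-bad site $y$ gives $2^n$ sites in $B(y,6m_n)$ that are $0$-bad and at mutual distances more than $8m_0$. They form one of $\Pi_n$ deterministic configurations, where $\Pi_0=1$ and $\Pi_{n+1}\leq(Cm_{n+1})^{2d}\Pi_n^2$. Hence $\Pi_n\leq(Cm_0^{2d})^{2^n}$. Also $\#B(0,m_{n+2})\leq(Cm_0^d)^{2^n}$, where $C$ depends on $N$ but not on $m_0$. The probability of the exceptional event is at most $\sum_n(Cm_0^{3d}p^{1/3})^{2^n}$, which is small for large $m_0$.\hfill$\Box$

The rest of the argument is deterministic. Let $I=H_0\cup\{0\}$. Call $y$ \emph{$n$-good} if it is not $n$-bad and $\dist(y,I)>6m_n$. Define $F_0=\Z^d$ and
$$F_{n+1}=\{y\in F_n;\ B(y,\Lambda m_n)\textrm{ contains no $n$-bad site}\}.$$
The next lemma says that, seen on $F_n$, the aggregate is fast and the holes are slow.

\begin{lemma}\label{le:scales}
For every $n$, each $n$-good site $y$ has the following properties.
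\begin{itemize}
\item[\rm(A)] Every lattice path from $y$ that leaves $B(y,r_n)$ meets $F_n\cap B(y,r_n)$.
\item[\rm(B)] If $y\in A_t$ and $F_n\cap D_{t+m_n}\cap B(y,3m_n)=\emptyset$, then $F_n\cap B(y,a_nm_n)\subset A_{t+m_n}$.
\item[\rm(C)] If $y\in F_n\cap D_t$, then $F_n\cap D_{t-m_n}$ meets $B(y,b_nm_n)$.
\end{itemize}
\end{lemma}

To prove it we need to lead the aggregate along curves.

\begin{lemma}\label{le:channel}
Assume (A) and (B) at level $n$, and write $m=m_n$. Let $\gamma:[t,t']\to\R^d$ have speed at most $a_n-2\epsilon_n$, where $t<t'$. Suppose that $A_t$ has a site within $\epsilon_nm$ of $\gamma(t)$. Suppose also that, for each $s\in[t,t']$, all sites of $B(\gamma(s),4m)$ are $n$-good and lie outside $F_n\cap D_{s+m}$. Then $F_n\cap B(\gamma(t'),\epsilon_nm)$ is non-empty, and it is contained in the aggregate at time $t+m\lceil(t'-t)/m\rceil$.
\end{lemma}

\emph{Proof:} Extend $\gamma$ as a constant after $t'$. By (A), each point of the curve is within $r_n+1\leq\epsilon_nm$ of $F_n$. Let $s=t+jm<t'$, and suppose that $u\in A_s$ is within $\epsilon_nm$ of $\gamma(s)$. Then $B(\gamma(s+m),\epsilon_nm)\subset B(u,a_nm)$, and (B) applies to $u$. The lemma follows by induction on $j$.\hfill$\Box$

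\emph{Proof of Lemma \ref{le:scales}:} For $n=0$, (A) is trivial, and (C) holds because (ii) and (iii) fail. For (B), follow a path that exists because (i) fails. No hole appears on it up to time $t+m_0$. So once one endpoint of an edge $e$ of the path is in the aggregate, the other one is there at most $\tau_e$ later.

Assume the lemma at level $n$, write $m=m_n$ and $m'=m_{n+1}$, and let $y$ be $(n+1)$-good. Let $x$ be an $n$-bad site in $B(y,5m')$. If there is none, let $x$ be any site outside $B(y,10m')$. Call $B(x,20m)$ the \emph{core}, and put $Z=B(x,2\Lambda m)$. Then:
\begin{itemize}
\item[--] all sites of $B(y,5m')$ outside the core are $n$-good;
\item[--] all sites of $F_n\cap B(y,4m')$ outside $Z$ belong to $F_{n+1}$;
\item[--] no site of $F_{n+1}\cap B(y,5m')$ lies in $B(x,\Lambda m)$.
\end{itemize}

For (A), take the first site of the path outside $B(x,(2\Lambda+1)m)$. It is within $(4\Lambda+3)m$ of $y$. Property (A) at level $n$, applied to the rest of the path, gives a site of $F_n\setminus Z$ within $5\Lambda m$ of $y$.

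For the other two properties we follow the holes backwards. If $w_0\in F_n\cap D_s$, repeated use of (C) gives sites $w_j\in F_n\cap D_{s-jm}$ with $\|w_{j+1}-w_j\|\leq b_nm$. We stop when the sequence enters the core or leaves $B(y,5m')$, and call it a \emph{trail}. It does stop, since $D_s=\emptyset$ for $s<0$. Let $t_0$ be the first time that $F_n\cap D_t$ meets the core, and let
$$\mathcal S=\{w\in F_n;\ \Lambda m/10\leq\|w-x\|\leq\Lambda m/10+m\}.$$

\emph{Claim 1. Suppose that $x\in B(y,4m')$, that $t_0<\infty$, and that no hole visits $F_n\cap B(x,\Lambda m)$ before $t_0$. Then no hole ever visits $\mathcal S$.}

Let $t_0\leq s\leq t_0+\Lambda m/4$ and $w\in F_n\cap D_s\cap B(x,\Lambda m/4)$. The trail from $w$ cannot leave $B(x,\Lambda m)$ before its time has dropped below $t_0$. By the hypothesis, it must enter the core before that happens. Hence
\begin{equation}\label{eq:cone}
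\|w-x\|\leq20m+b(s-t_0).
\end{equation}

Consider a component of $D_{t_0}$ that meets the core. If it left $B(x,25m)$, then by (A) it would contain a site of $F_n$ violating (\ref{eq:cone}) with $s=t_0$. So it misses $H_0$ and is adjacent to $A_{t_0}$. The aggregate is connected and contains the origin, which is far from $x$. Therefore it has a site $u$ with $29m\leq\|u-x\|\leq30m$ at time $t_0$. This is the lead that we need.

Let $w\in\mathcal S$. Lemma \ref{le:spiral} gives a curve from $u$ to $w$ with
$$\|\gamma(s)-x\|=\|u-x\|+a(s-t_0),$$
which arrives at a time $t'\leq t_0+\Lambda m/5$. By (\ref{eq:cone}), $\gamma(s)$ is at distance at least $8m$ from the core and from $F_n\cap D_{s+m}$. Lemma \ref{le:channel} gives $w\in A_{t'+m}$. Since $w\notin D_{t'+m}$, the claim follows.

\emph{Claim 2. Let $w\in F_n\cap D_s\cap B(y,2m')$ with $\|w-x\|>\Lambda m/2$, and let $j$ be an integer with $0\leq j\leq m'/m$. Then $F_{n+1}\cap D_{s-jm}$ has a site within $b_njm+9\Lambda m$ of $w$.}

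Take a trail from $w$. If $w_0,\ldots,w_j$ all lie outside $Z$, then $w_j$ is the required site. Otherwise let $i\leq j$ be the first index with $w_i\in Z$. Then $x\in B(y,4m')$. We find a site $w^*\in F_n\cap D_{s-im}\cap Z$ with a trail that avoids the core and whose times are at most $s-im,\ s-(i+1)m,\ldots$

If the trail from $w$ never enters the core, take $w^*=w_i$. If it does, then $t_0\leq s-im$, and the trail has a site in $\mathcal S$. By Claim 1, a hole visits some $w^*\in F_n\cap B(x,\Lambda m)$ before $t_0$. A trail started from this visit cannot enter the core.

The trail from $w^*$ stops only by leaving $B(y,5m')$. Follow it for $j-i$ steps. If it is then in $Z$, follow it further until it first leaves $Z$. The site reached lies in $F_n\cap D_{s-jm}\setminus Z$, and it is within $b_njm+4\Lambda m+(4\Lambda+1)m$ of $w$. It is thus in $B(y,4m')$ and belongs to $F_{n+1}$. This proves Claim 2.

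Property (C) at level $n+1$ is Claim 2 with $w=y$ and $j=m'/m$.

Finally, assume the hypothesis of (B) at level $n+1$. Claim 2 with $j=0$ shows that
$$F_n\cap D_{t+m'}\cap B(y,2m')\subset B(x,\Lambda m/2).$$
Since $A_t$ joins $y$ to the origin, it has a site $u$ with $\|u-y\|\leq3\Lambda m$ and $\|u-x\|\geq\Lambda m$. Let $w\in F_{n+1}\cap B(y,a_{n+1}m')$. Take the segment from $u$ to $w$, and replace its part within distance $\Lambda m$ of $x$ by a curve on the sphere of that radius. The resulting curve has length at most
$$a_{n+1}m'+(L+3)\Lambda m\leq(a_n-2\epsilon_n)(m'-m).$$
Its $4m$-neighborhood lies in $B(y,2m')\setminus B(x,\Lambda m/2)$. Lemma \ref{le:channel} gives $w\in A_{t+m'}$.\hfill$\Box$

\emph{Proof of Proposition \ref{pr:key}:} Assume the event in Lemma \ref{le:bad}. Let $w\in F_n\cap D_t$ with $\|w\|+t\leq m_{n+2}$. Property (C) can be iterated from $w$ until we come within $6m_n$ of $I$. Hence
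$$\dist(w,I)\leq6m_n+bt.$$
It follows that a curve satisfies the condition on $B(\gamma(t),4m_n)$ in Lemma \ref{le:channel} as long as
\begin{equation}\label{eq:safe}
\dist(\gamma(t),I)\geq bt+20m_n\qquad\textrm{and}\qquad\|\gamma(t)\|+t\leq m_{n+2}/2.
\end{equation}

We first let the aggregate run along the axis. Put $e=e_1/\|e_1\|$ and $r=\|j_0e_1\|$, so that $Jm_0\leq r\leq Jm_0+1$. Let $s\geq r$ and $y\in I$. If $\|y\|\leq2s$, then
$$\|se-y\|\geq s-\|e_1\|y_1\geq s-m_0-\delta\|y\|/2\geq(1-2\delta)s.$$
If $\|y\|>2s$, the same lower bound is clear. Thus $\gamma(t)=(r+at)e$ satisfies
$$\dist(\gamma(t),I)\geq bt+\delta(r+t).$$
Let $\theta_0=0$ and $\theta_n=Jm_n$ for $n\geq1$. Then (\ref{eq:safe}) holds at level $n$ on $[\theta_n,\theta_{n+1}]$. The length of this interval is a multiple of $m_n$, and $\epsilon_nm_n$ increases with $n$. By Lemma \ref{le:channel} and induction, $A_{\theta_n}$ has a site within $\epsilon_nm_n$ of $\gamma(\theta_n)$ for every $n$.

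Now let $n$ be so large that $I\subset B(0,m_n)$ and $\|\gamma(\theta_n)\|\leq\theta_n$. Let $w\in F_n$ with $\Lambda_0\theta_n\leq\|w\|\leq2\Lambda_0\theta_{n+1}$. From time $\theta_n$ on, replace the axis by a spiral to $w$ whose norm at time $t$ is $r+at$. Its distance from $I$ is at least $at-m_n\geq bt+20m_n$, so (\ref{eq:safe}) holds. Therefore $w$ is in the aggregate at time $\|w\|/a+m_n$.

Given a large $t$, put $R'=(1-4\delta)t$ and choose $n$ with $\Lambda_0\theta_n\leq R'<\Lambda_0\theta_{n+1}$. Then $\delta t\geq20m_n$, so all $w\in F_n$ with $R'\leq\|w\|\leq R'+3m_n$ belong to $A_t$. By (A), every path from $B(0,R')$ to infinity contains such a site.\hfill$\Box$

\section{Proof of Theorem \ref{th:main}}

A site joins the aggregate only when an edge to the aggregate rings. So $A_t\subset\{y;\ T(0,y)\leq t\}$, and the outer bound follows from the shape theorem.

For the inner bound, choose $\delta$ as in Section 5 with $5\delta\leq\varepsilon$. Enlarge $K$ in Proposition \ref{pr:descent} to an integer that is at least $6/\delta$. Choose $m_0\geq5K$ and $\rho_0\geq1-\kappa/10$ as in Proposition \ref{pr:key}. Let $G$ be the event that $B(0,(1-\varepsilon)t)\subset\bar A_t$ for all large $t$. We show that there is a $c_0>0$ such that $G$ has probability at least $c_0$ from every state. The Markov property then gives $P(G\,|\,\mathcal F_t)\geq c_0$ for all $t$, and L\'evy's 0-1 law gives $P(G)=1$.

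Any state is $K^{2^j}$-exposed for some $j$. Apply Proposition \ref{pr:descent} $j$ times. With probability at least $1-\sum_{i\geq1}K^{-2^i}\geq1/2$, we reach a state that is $K$-exposed at some site. Take this site as the origin and restart the clock. Then
$$y_1\leq K+\delta|y|/6\qquad\textrm{for all }y\in U_0.$$
In particular, the sites $je_1$ and $je_1+e_2$ hold fresh labels for $j>2K$.

Consider the following sequence of events on the positive first axis.
\begin{itemize}
\item[1.] The lowest fresh label above the highest aggregate site on the axis walks down the axis, jumps into the aggregate and is a particle. This is repeated until the aggregate contains $3Ke_1$. The holes pushed along the axis now have heights in $(3K,5K]$.
\item[2.] Each of these holes takes one step in the direction $e_2$.
\item[3.] The aggregate grows straight along the axis to $j_0e_1$.
\end{itemize}
The number of rings and marks involved is bounded independently of the state.

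Fix $s=1/(4d)$, so that the edges ringing in $[0,s]$ form a subcritical percolation. Fix a cube $V$ around the origin that contains all edges used above. Take it so large that the following has probability at least $1/2$: for every $y\notin V$, the cluster of $y$ formed by the ringing edges that do not meet $V$ has diameter at most $\delta|y|/6$ in the maximum norm. Independently of this, there is a probability bounded away from 0 that the sequence above takes place during $[0,s]$ while no other ring occurs on an edge meeting $V$.

On these two events, every $y\in H_s$ satisfies $y_1\leq5K+\delta|y|/2$, and $j_0e_1\in A_s$. So Proposition \ref{pr:key} applies at time $s$. Its conclusion implies $G$, since the shifts in space and time are finite and $4\delta<\varepsilon$. This gives the constant $c_0$.\hfill$\Box$

\section{Proof of Theorem \ref{th:low}}

Take $K\geq100$ in Proposition \ref{pr:descent}. Define $s(k)=K^{-2}$ for $K\leq k<K^2$, and $s(k)=(1-5/\sqrt k)\,s(\sqrt k)$ for $k\geq K^2$. Then $s_*=\inf_ks(k)>0$. We claim that, from any state that is $k$-exposed at the origin,
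\begin{equation}\label{eq:speed}
P\big(X_{k^M}\geq s(k)k^M\big)\geq1-2/k.
\end{equation}
For $k<K^2$ this is contained in Proposition \ref{pr:descent}. Let $k\geq K^2$, and assume the claim for $\sqrt k$.

Put $t_*=k^{M/2}$. The interval $[k^{M-1},k^M]$ contains $n\geq(1-2/k)k^M/t_*$ consecutive intervals of length $t_*$. Consider one of them, starting at time $t$. Say that it \emph{fails} if the state at time $t$ is $\sqrt k$-exposed at $z_t$, but the event in (\ref{eq:speed}) does not occur for the process restarted there with parameter $\sqrt k$. Given the past, this has probability at most $2/\sqrt k$. By Azuma's inequality, more than $3n/\sqrt k$ intervals fail with probability at most $e^{-cn/k}\leq1/k$, provided that $K$ is large.

Assume that at most that many fail, and that the event in Proposition \ref{pr:descent} occurs. At the end of an interval that does not fail, the aggregate has a site $w$ with $|w-z_t|\leq k^{2M}$ and
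$$w_1-(z_t)_1-k^{-M}|w-z_t|\geq s(\sqrt k)\,t_*.$$
Then $w\in Q$, and $X$ has increased by at least $s(\sqrt k)t_*$ during the interval. Hence
$$X_{k^M}\geq(1-3/\sqrt k)(1-2/k)\,s(\sqrt k)\,k^M\geq s(k)k^M,$$
which proves (\ref{eq:speed}).

The state $(\{0\},\emptyset)$ is $k$-exposed for all $k$. Apply (\ref{eq:speed}) with $k=2^i$. By the Borel--Cantelli lemma, almost surely the aggregate has height at least $s_*2^{iM}$ at time $2^{iM}$ for all large $i$. The height is non-decreasing, so the theorem holds with $s=2^{-M}s_*$.\hfill$\Box$

\section*{References}

Auffinger, A., Damron, M. and Hanson, J. (2017): \emph{50 Years of First-Passage Percolation}, American Mathematical Society.

Chayes, L. and Swindle, G. (1996): Hydrodynamic limits for one-dimensional particle systems with moving boundaries, \emph{Ann. Probab.} \textbf{24}, 559--598.

Cox, J.T. and Durrett, R. (1981): Some limit theorems for percolation processes with necessary and sufficient conditions, \emph{Ann. Probab.} \textbf{9}, 583--603.

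Dauvergne, D. and Sly, A. (2023): Spread of infections in a heterogeneous moving population, \emph{Probab. Theory Related Fields} \textbf{187}, 73--131.

Deijfen, M., H\"aggstr\"om, O. and Bagley, J. (2004): A stochastic model for competing growth on $\R^d$, \emph{Markov Process. Related Fields} \textbf{10}, 217--248.

H\"aggstr\"om, O. and Pemantle, R. (2000): Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model, \emph{Stoch. Proc. Appl.} \textbf{90}, 207--222.

Kesten, H. (1993): On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} \textbf{3}, 296--338.

Kesten, H. and Sidoravicius, V. (2008): A problem in one-dimensional diffusion-limited aggregation (DLA) and positive recurrence of Markov chains, \emph{Ann. Probab.} \textbf{36}, 1838--1879.

Liggett, T.M. (1985): \emph{Interacting Particle Systems}, Springer.

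Richardson, D. (1973): Random growth in a tessellation, \emph{Proc. Cambridge Phil. Soc.} \textbf{74}, 515--528.

Sidoravicius, V. and Stauffer, A. (2019): Multi-particle diffusion limited aggregation, \emph{Invent. Math.} \textbf{218}, 491--571.

Sly, A. (2021): On one-dimensional multi-particle diffusion limited aggregation, in \emph{In and Out of Equilibrium 3: Celebrating Vladas Sidoravicius}, Birkh\"auser.

\end{document}
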